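# A superlinear elliptic Dirichlet problem with exactly three nontrivial solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A superlinear subcritical Dirichlet problem $-\Delta u=f(x,u)$ has infinitely many solutions if $f$ is odd in $u$. A long-standing question asks whether oddness can be dropped. We show that it cannot, in any dimension $N\ge2$. On every smooth bounded domain we construct a nonlinearity for which the problem has exactly three nontrivial solutions. It is comparable to a pure power and satisfies both the Ambrosetti–Rabinowitz condition and the strict Nehari monotonicity condition. Thus the three-solution theorem of Z.-Q. Wang is optimal.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain and consider

$$-\Delta u=f(x,u),\qquad u\in H^1_0(\Omega).\tag{1.1}$$

Write $F(x,s)=\int_0^sf(x,t)\,dt$. Let $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ otherwise. The classical superlinear hypotheses are the following.

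- **(H1)** $f\in C^1(\overline\Omega\times\mathbb R)$ and $|f_s(x,s)|\le C(1+|s|^{p-2})$ for some $p\in(2,2^*)$.
- **(H2)** $f(x,s)=o(s)$ as $s\to0$, uniformly in $x$.
- **(H3)** For some $\alpha>2$, $0<\alpha F(x,s)\le sf(x,s)$ for all $s\ne0$.

The Nehari manifold method uses a further condition.

- **(H4)** $s\mapsto f(x,s)/|s|$ is strictly increasing on $(-\infty,0)$ and on $(0,\infty)$.

### Known results

Under (H1)–(H3), Ambrosetti and Rabinowitz [2] found a positive and a negative solution. Wang [22] found a third nontrivial solution. For the existence of a sign-changing solution see [6, 7, 8].

If $f$ is odd in $s$, there are infinitely many solutions [2]. Szulkin and Weth [20] proved this for $-\Delta-\lambda$ under (H4), with (H3) weakened to $F/s^2\to\infty$. De Paiva, Kryszewski and Szulkin [9, Theorem 1.2] then allowed non-strict monotonicity.

Whether infinitely many solutions exist without oddness is a question of Rabinowitz and Struwe; see [19, Chapter II] and the history in [13]. The evidence has pointed to a positive answer.

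- Oddness is unnecessary in one dimension and in radial problems [14, 18].
- The equation $-\Delta u=|u|^{q-1}u+h(x)$ has infinitely many solutions for every $h\in L^2$ if $q>1$ and $(N-2)q<N$. This is due to Bahri and Lions [5] and Tanaka [21], following [4, 15, 17].
- For generic $h$, the same holds for every subcritical $q$ (Bahri [3]).

A recent preprint of C. Li and S. Li [13, Theorem 1.1] asserts a positive answer under (H1)–(H3).

### New results

We prove that the answer is negative.

**Theorem 1.** *Let $N\ge2$ and let $\Omega\subset\mathbb R^N$ be any smooth bounded domain. There is $q_0\in(1,2^*-1)$ such that for each $q\in(1,q_0]$ there is a nonlinearity*

$$f(x,s)=a(x,s)|s|^{q-1}s,\qquad a\in C^\infty(\mathbb R^N\times\mathbb R),$$

*with the following properties. For some constants $\delta,c,C>0$,*

$$c\le a\le C,\qquad (1+\delta)\frac{f(x,s)}s\le f_s(x,s)\le C|s|^{q-1}\quad(s\neq0).\tag{1.2}$$

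*In particular, (H1)–(H4) hold. Moreover:*

1. *Problem (1.1) has exactly three nontrivial solutions. One is positive, one is negative and one changes sign. All are nondegenerate.*
2. *For every $h\in L^\infty(\Omega)$, every solution $u\in H_0^1(\Omega)$ of $-\Delta u=f(x,u)+h$ satisfies*
$$\|u\|_\infty^q\le C(1+\|h\|_\infty).\tag{1.3}$$
3. *For all $h$ in a nonempty open subset of $L^\infty(\Omega)$, the equation $-\Delta u=f(x,u)+h$ has no solution in $H_0^1(\Omega)$.*

The bound (1.3) involves no restriction on sign, energy or Morse index. Part 3 shows that the theorems of Bahri and Bahri–Lions fail if the pure power is replaced by a function comparable to it.

**Theorem 2.** *Let $\Omega$ and $q$ be as in Theorem 1, and let $\lambda\in\mathbb R$. There is $f=a(x,s)|s|^{q-1}s$, with $a\in C^1(\overline\Omega\times\mathbb R)$, satisfying (1.2), for which*

$$-\Delta u-\lambda u=f(x,u),\qquad u\in H_0^1(\Omega),$$

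*has only finitely many solutions.*

So oddness cannot be removed from the bounded-domain multiplicity theorems of [9, 20], for any $\lambda$ and any smooth domain of dimension at least two.

Our nonlinearity satisfies all the hypotheses of [13, Theorem 1.1], so that statement cannot hold as written. We do not analyse its proof here.

Our examples depend on $x$, and $q_0$ is obtained by compactness and may be close to $1$. We make no claim about autonomous nonlinearities or about the Bahri–Lions conjecture for the exact power.

### The idea

A *positive well* is a small ball in which the equation contains a term $Vu^+$, with $V$ larger than the first Dirichlet eigenvalue. As in the Ambrosetti–Prodi problem [1], a solution cannot be positive throughout such a ball. Since points have zero capacity when $N\ge2$, a shrinking well imposes the constraint $u\le0$ at its centre but leaves no source term in the limit equation. Negative wells impose $u\ge0$. Lattices of wells of both signs therefore make the equation overdetermined.

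We switch on finer and finer lattices, of alternating signs, as $|u|$ increases. A well that is just being switched on can carry a spike. All such spikes have the same sign, and the older lattices exclude them through a Liouville theorem. A blow-up argument in the spirit of Gidas and Spruck [10] makes this exclusion uniform over all scales. Only two initial wells remain able to carry spikes, and they give $2^2$ solutions, including $0$.

## 2. Notation and wells

Throughout, $N\ge2$. We write $s^\pm=\max(\pm s,0)$ and $B_r=B_r(0)$, and $\operatorname{avg}_B$ denotes the mean over $B$. Put

$$[u]=\sup_{y\in\mathbb R^N}\int_{B_1(y)}|u|,\qquad \Gamma(r)=\int_r^1s^{1-N}\,ds .$$

Note that $\Gamma(r)\to\infty$ as $r\to0$.

Functions in $H_0^1$ are extended by zero. Our Dirichlet problems are subcritical with bounded forcing, so their weak solutions belong to $W^{2,p}$ for all $p<\infty$. A solution is *nondegenerate* if the linearized Dirichlet operator has trivial kernel.

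We use Kato's inequality $-\Delta u^+\le 1_{\{u>0\}}(-\Delta u)$, which also holds for the zero extension of a Dirichlet solution. We also use three standard facts.

- **(T1) Local boundedness** [11, Chapter 4]. If $0\le w\in H^1(B_{2r})$ and $-\Delta w\le Ar^{-2}w+\eta$, with constants $A,\eta\ge0$, then $\sup_{B_r}w\le C(N,A)(\operatorname{avg}_{B_{2r}}w+r^2\eta)$.
- **(T2) Harnack's inequality.** If $0<w\in H^2(B_{2r})$ and $|\Delta w|\le Ar^{-2}w$, then $\sup_{B_r}w\le C(N,A)\inf_{B_r}w$.
- **(T3) Unique continuation** (see [12]). If $w\in H^2_{\rm loc}$ satisfies $|\Delta w|\le C|w|$ in a connected open set and vanishes on a nonempty open subset, then $w\equiv0$.

Let $K=\lambda_1(B_{1/2})+1$, where $\lambda_1$ is the first Dirichlet eigenvalue. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le K$ and $\chi=K$ on $B_{1/2}$. Set

$$V_{z,r}(x)=r^{-2}\chi\big((x-z)/r\big).$$

Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$.

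Let $\xi=(\frac12,\dots,\frac12)$. The theorems are invariant under dilations and translations of $\Omega$. We may therefore assume that $B_1(z_\pm)\subset\Omega$ for two distinct points $z_\pm\in\mathbb Z^N+\xi$. Define

$$Z_0=\{z_+,z_-\},\qquad Z_j=\{z\in2^{-j}(\mathbb Z^N+\xi):B_{2^{-j}}(z)\subset\Omega\}\quad(j\ge1).$$

If $i<j$, then $Z_i\subset2^{-j}\mathbb Z^N$. Hence the sets $Z_j$ are disjoint, and

$$|z-z'|\ge2^{-j-1}\qquad\text{for distinct }z\in Z_i,\ z'\in Z_j,\ i\le j.\tag{2.1}$$

Let $0<\varepsilon\le1/32$. Each $z\in Z_j$ is the centre of a *well of generation $j$*: the ball of radius $\varepsilon2^{-j}$, with potential $V_z=V_{z,\varepsilon2^{-j}}$. Its *sign* is $\sigma_z=(-1)^j$ if $j\ge1$, while $\sigma_{z_\pm}=\pm1$. For $t>0$ put

$$\Lambda_j(x,s)=\sum_{z\in Z_j}\sigma_zV_z(x)(\sigma_zs)^+,\qquad 
\Lambda_j^t(x,s)=\sum_{z\in Z_j}V_z(x)\,\theta(\sigma_zs/t)\,s .$$

Thus $\Lambda_j^t$ vanishes for $|s|\le t$ and equals $\Lambda_j$ for $|s|\ge2t$.

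The main step is the following estimate, which is uniform in both $k$ and $t$.

**Proposition 3.** *For every sufficiently small $\varepsilon>0$ there is $C_*=C_*(\Omega,\varepsilon)$ with the following property. If $k\ge1$, $t>0$, $e\in L^\infty(\Omega)$, and $u\in H_0^1(\Omega)$ solves*

$$-\Delta u=\sum_{j=0}^{k-1}\Lambda_j(x,u)+\Lambda_k^t(x,u)+e,\tag{2.2}$$

*then $\|u\|_\infty\le C_*4^{-k}\|e\|_\infty$.*

We prove it in Section 5, after two lemmas.

## 3. One small well

**Lemma 4.** *Let $0<r\le1/32$. Let $u\in W^{2,p}(B_{1/4})$ for all $p<\infty$, with $\int_{B_{1/4}}|u|\le1$ and*

$$-\Delta u=\mu+bu+e,\qquad 0\le\mu\le V_{0,r}u^+,\quad 0\le b\le b_0,\quad |e|\le1 .$$

*Put $Q=\int\mu$. Then, with positive constants depending only on $N$ and $b_0$:*

*(a) $Q\le C$, and $-\Delta u\ge-C$ in $B_{1/8}$.*

*(b) $cQ\Gamma(r)-C\le u\le C(Q\Gamma(r)+1)$ in $B_r$.*

*(c) If $\tau\ge0$ and $\mu=V_{0,r}u$ wherever $u\ge\tau$, then $\min_{\overline B_{r/2}}u\le\tau+r^2$.*

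*Proof.* (a) Test the equation with a fixed nonnegative function in $C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/32}$. This gives $Q\le C$.

By Kato's inequality, $-\Delta u^-\le b_0u^-+1$. So (T1) gives $u\ge-C$ in $B_{1/8}$. The lower bound for $-\Delta u$ follows from the equation.

(b) Choose $C_0$ so that $w=u+C_0\ge1$ in $B_{1/8}$. In that ball $|u|\le Cw$, and hence $|bu+e|\le Cw$ and $|\Delta w|\le Cr^{-2}w$. Put $\Phi(s)=\operatorname{avg}_{B_s}w$. By (T2), $w$ is comparable to $\Phi(2r)$ throughout $B_{2r}$.

Green's formula gives

$$-\Phi'(s)=\frac1{2s}\operatorname{avg}_{B_s}\big((s^2-|x|^2)(-\Delta w)\big).$$

Since $\mu$ is supported in $B_r$, for $2r\le s\le1/8$ this takes the form

$$-\Phi'(s)=\alpha_1(s)Qs^{1-N}+\alpha_2(s)\Phi(s),\qquad c\le\alpha_1\le C,\quad|\alpha_2|\le C.$$

Also $1\le\Phi(1/8)\le C$. Integrating this linear equation shows that $\Phi(2r)$ is comparable to $1+Q\int_{2r}^{1/8}s^{1-N}ds$. That quantity is comparable to $1+Q\Gamma(r)$, which proves (b).

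(c) Suppose $u>\tau+r^2$ on $\overline B_{r/2}$. Then in this ball

$$-\Delta u\ge Kr^{-2}u-1>(K-1)r^{-2}u=\lambda_1(B_{r/2})u .$$

Let $\phi>0$ be the first Dirichlet eigenfunction of the ball. Then

$$\int(-\Delta u)\phi=\lambda_1(B_{r/2})\int u\phi+\int_{\partial B_{r/2}}u\,\partial_n\phi\le\lambda_1(B_{r/2})\int u\phi,$$

a contradiction. ∎

## 4. A Liouville theorem

**Lemma 5.** *Let $Y_+,Y_-\subset\mathbb Z^N$ be cosets of sublattices of rank $N$. Let $b\in L^\infty(\mathbb R^N)$ have compact support. Let*

$$\nu=\sum_{z\in\mathbb Z^N+\xi}m_z\delta_z,\qquad m_z\in\{0\}\cup[m_*,\infty),$$

*for some $m_*>0$. Suppose that $[v]<\infty$ and*

$$-\Delta v=bv+\nu\ \text{ in }\mathcal D'(\mathbb R^N),\qquad v\le0\text{ on }Y_+,\qquad v\ge0\text{ on }Y_- .$$

*Then $v=0$.*

Away from the atoms of $\nu$, elliptic regularity gives $v\in W^{2,p}_{\rm loc}$ for all $p<\infty$. So the pointwise conditions make sense.

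*Proof.* **Step 1: $\nu$ has finite mass.** Suppose not. Choose a finite partial sum $\nu'$ of $\nu$ with $\nu'(\mathbb R^N)+\int bv>0$. Let $P$ be the Newtonian potential (logarithmic if $N=2$) of the compactly supported measure $\nu'+bv$. Then $S=v-P$ satisfies $-\Delta S=\nu-\nu'\ge0$. We take its superharmonic representative.

Outside a compact set, $v$ is superharmonic. Since $[v]<\infty$, the mean value inequality shows that $v$ is bounded below near infinity.

If $N=2$, then $P\to-\infty$ and so $S\to+\infty$ at infinity. This contradicts the minimum principle.

If $N\ge3$, then $P\to0$ at infinity and $P>0$ near infinity. Thus $\ell=\inf S$ is finite. The means of the nonnegative superharmonic function $S-\ell$ over $B_R(x)$ decrease, as $R\to\infty$, to a limit. This limit is independent of $x$ and is at most $S(x)-\ell$. Therefore

$$\operatorname{avg}_{B_R}(S-\ell)\to0 .\tag{4.1}$$

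For large $y\in Y_-$, the function $v$ is harmonic in $B_{1/4}(y)$, and

$$\operatorname{avg}_{B_{1/4}(y)}S=v(y)-P(y)\ge-o(1)\qquad(|y|\to\infty).$$

These disjoint balls occupy a positive proportion of space, so (4.1) forces $\ell\ge0$. Then $v\ge P>0$ near infinity, which contradicts $v\le0$ on $Y_+$.

**Step 2: $v$ vanishes.** Every atom has mass at least $m_*$, so there are finitely many atoms. Hence $v$ is harmonic outside a ball, and it is bounded there because $[v]<\infty$.

Suppose $v$ does not vanish identically near infinity. The first nonzero term of its expansion in spherical harmonics gives

$$v(x)=|x|^{-l}\big(\Theta(x/|x|)+o(1)\big)\qquad(|x|\to\infty),$$

with $l\ge0$ and $\Theta$ continuous and not identically zero. So $v$ has a strict sign in the far part of an open cone. That set contains arbitrarily large balls, and so contains points of both $Y_+$ and $Y_-$. This is impossible.

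Thus $v=0$ near infinity. The complement of the finite set of atoms is connected, so (T3) gives $v=0$. ∎

## 5. Proof of Proposition 3

### Step 1: rescaling

Replace $\Omega$ by $2^k\Omega$, $u$ by $(-1)^ku(2^{-k}\cdot)$, and $e$ by $(-1)^k4^{-k}e(2^{-k}\cdot)$. Multiply the signs of all wells by $(-1)^k$. Call the wells of generation $k$ *new* and those of earlier generations *old*. The new wells are positive, and the equation becomes

$$-\Delta u=\sum_z\mu_z+e,\qquad
\mu_z=\begin{cases}\sigma_zV_z(\sigma_zu)^+&\text{for old wells},\\ V_z\,\theta(u/t)\,u&\text{for new wells}.\end{cases}\tag{5.1}$$

Here $V_z=V_{z,r_z}$, with $r_z=\varepsilon2^{k-j}$ in generation $j$. The following properties hold, and they survive translation by integer vectors.

- **(G1)** Old centres lie in $\mathbb Z^N$ and new centres lie in $\mathbb Z^N+\xi$.
- **(G2)** Distinct centres satisfy $|z-z'|\ge\min(r_z,r_{z'})/(2\varepsilon)\ge1/2$.
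- **(G3)** The ball $B_{r_z/\varepsilon}(z)$ lies in the domain. In particular, every well is at distance at least $3/4$ from the boundary.
- **(G4)** For every $\rho>0$, $\sum_{r_z\ge\rho}V_z\le2K\rho^{-2}$.

Property (G2) follows from (2.1). Property (G4) holds because wells of one generation are disjoint and the radii form a geometric progression.

By Kato's inequality and (G4), $-\Delta|u|\le2K\varepsilon^{-2}|u|+\|e\|_\infty$ in $\mathbb R^N$. So (T1) gives $\|u\|_\infty\le C_\varepsilon([u]+\|e\|_\infty)$. It therefore suffices to prove that $[u]\le C\|e\|_\infty$ in (5.1), for all small $\varepsilon$ and all $k,t$.

Suppose this fails. Equation (5.1) is invariant under multiplication of $(u,e,t)$ by a positive number. So there are solutions $u_n$, with data $\varepsilon_n,k_n,t_n,e_n$, such that

$$\varepsilon_n\to0,\qquad[u_n]=1,\qquad1\ge\|e_n\|_\infty\to0 .$$

After integer translations we may also assume

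$$\int_{B_{N+1}}|u_n|\ge\tfrac12 .\tag{5.2}$$

Denote the translated domains by $\Omega_n$. We pass to subsequences freely.

### Step 2: compactness

There are two cases.

**(I)** $k_n$ is constant. By (5.2) the translations are bounded. We may assume that $\Omega_n=D$ is a fixed bounded domain and that the centres are fixed. Let $Y_+$ consist of the centre of the positive well of generation $0$, and let $Y_-=\emptyset$.

**(II)** $k_n\to\infty$. Since $\partial\Omega$ is smooth, $\Omega_n$ converges locally to a domain $D$ which is a half-space or $\mathbb R^N$. The negative wells of generation $k_n-1$ are centred on a coset of $2\mathbb Z^N$ in $\mathbb Z^N$. The positive wells of generation $k_n-2$ are centred on a coset of $4\mathbb Z^N$ in $\mathbb Z^N$. We may assume both cosets are independent of $n$. Let $Y_-$ and $Y_+$, respectively, consist of those points $y$ of these cosets for which $B_5(y)\subset D$.

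In both cases $Y_+\ne\emptyset$. Each $y\in Y_\pm$ is, for large $n$, the centre of an old well of sign $\pm$ whose radius tends to zero.

Call a well *small* if its radius is at most $1/32$. By (G4), the other wells together contribute a term $b_nu_n$ to (5.1), where $0\le b_n\le b_0:=2K\cdot32^2$. If $z$ is the centre of a small well, then $B_{1/4}(z)$ lies in $\Omega_n$ and meets no other small well. Hence Lemma 4 applies to $\sigma_zu_n(z+\cdot)$. In particular,

$$Q_n(z):=\int|\mu_z|\le C\qquad\text{for every small well}.$$

It follows that $u_n$ and $\Delta u_n$ are bounded in $L^1_{\rm loc}(D)$. So $(u_n)$ is relatively compact in $L^1_{\rm loc}(D)$.

Let $d_n(x)=\operatorname{dist}(x,\mathbb R^N\setminus\Omega_n)$. By (G3), $|\Delta u_n|\le1$ where $0<d_n<3/4$. Applying (T1) to the zero extension of $|u_n|$ gives $|u_n|\le C$ where $d_n\le1/2$. The domains $\Omega_n$ satisfy a uniform exterior ball condition, so the usual barrier gives

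$$|u_n|\le Cd_n\qquad\text{where }d_n\le1/2.\tag{5.3}$$

Consequently $u_n\to v$ in $L^1_{\rm loc}(\mathbb R^N)$. The limit vanishes outside $D$, satisfies $[v]\le1$, and obeys the analogue of (5.3) near $\partial D$. By (5.2), $v\ne0$.

### Step 3: the limit equation

*Old wells.* For $z\in\mathbb Z^N$, let $r_n(z)$ be the radius of the well centred at $z$, or $0$ if there is none. By a diagonal argument we may assume that $r_n(z)\to r(z)\in[0,\infty]$ for each $z$, and that the presence and sign of a well at $z$ are eventually constant.

- If $r(z)=0$, then Lemma 4(b) and (c), with $\tau=0$, give $Q_n(z)\le C/\Gamma(r_n(z))\to0$.
- If $r(z)=\infty$, then the potential of the well tends to zero uniformly.
- If $0<r(z)<\infty$, then $\mu_z\to\sigma_zV_{z,r(z)}(\sigma_zv)^+$ in $L^1$. This limit has the form $bv$, with $b$ bounded and compactly supported.

By (G2), the last alternative occurs for at most one $z$. By (G3), it can occur only if $D=\mathbb R^N$. If it does not occur, put $b=0$.

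*New wells.* For $z\in\mathbb Z^N+\xi$ we may assume $Q_n(z)\to m_z\ge0$, where $Q_n(z)=0$ if there is no well at $z$. Then $\mu_z\to m_z\delta_z$ as measures. We may also assume

$$t_n/\Gamma(\varepsilon_n)\to t_\infty\in[0,\infty].$$

Lemma 4(b) and (c), with $\tau=2t_n$, give $Q_n(z)\Gamma(\varepsilon_n)\le C(1+t_n)$. So if $t_\infty=0$, all $m_z$ vanish.

If $m_z>0$, then for large $n$ the function $u_n$ exceeds $t_n$ somewhere in the well. Lemma 4(b) gives $t_n\le C(Q_n(z)\Gamma(\varepsilon_n)+1)$, and hence $m_z\ge t_\infty/C$. In every case, therefore, the nonzero $m_z$ have a common positive lower bound.

*Distant centres.* Let $R'>R$. A well that meets $B_R$ and has its centre outside $B_{R'}$ has radius at least $R'-R$. By (G4), all such wells together contribute at most $2K(R'-R)^{-2}|u_n|$ in absolute value on $B_R$.

Letting first $n\to\infty$ and then $R'\to\infty$, we obtain

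$$-\Delta v=bv+\nu\quad\text{in }\mathcal D'(D),\qquad\nu=\sum_zm_z\delta_z .$$

### Step 4: the sign constraints

Let $y\in Y_+$. By Lemma 4(c) there are points $y_n\to y$ with $u_n(y_n)\le o(1)$. By Lemma 4(a), $-\Delta u_n\ge-C$ in $B_{1/8}(y)$. Thus, for fixed $0<s<1/16$,

$$\operatorname{avg}_{B_s(y_n)}u_n\le u_n(y_n)+Cs^2 .$$

Letting $n\to\infty$ gives $\operatorname{avg}_{B_s(y)}v\le Cs^2$. By (G1), $y$ is not an atom of $\nu$, so $v$ is continuous at $y$. Hence $v(y)\le0$. The same argument applied to $-u_n$ gives $v\ge0$ on $Y_-$.

### Step 5: contradiction

If $D=\mathbb R^N$, Lemma 5 gives $v=0$.

Otherwise $b=0$ and $v$ is superharmonic in $D$. It tends to zero at $\partial D$ by (5.3). It is bounded below by (5.3), the bound $[v]\le1$ and the mean value inequality. The minimum principle, in its Phragmén–Lindelöf form if $D$ is a half-space, gives $v\ge0$. Since $v\le0$ at a point of $Y_+\subset D$, the strong minimum principle gives $v=0$.

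Both cases contradict $v\ne0$. ∎

## 6. The two initial wells

We return to the unscaled domain $\Omega$. For $\sigma\in\{+,-\}$ write $V_\sigma=V_{z_\sigma,\varepsilon}$ and $U_\sigma=B_\varepsilon(z_\sigma)$.

**Proposition 6.** *There is $T>0$ such that, for every sufficiently small $\varepsilon$, there are smooth functions $g_\pm:\mathbb R\to\mathbb R$ with the following properties. Each $g_\sigma(s)$ vanishes for $s\le1$ and equals $s$ for large $s$, and $g_\sigma(s)/s$ is nondecreasing on $(0,\infty)$. With*

$$f_0(x,s)=V_+(x)g_+(s)-V_-(x)g_-(-s),$$

*the problem*

$$-\Delta u=f_0(x,u)+h,\qquad u\in H_0^1(\Omega),\tag{6.1}$$

*has no solution if $\|h-T\|_\infty\le1$. For $h=0$ it has at most four solutions, all nondegenerate. If it has four, one of them changes sign.*

*Proof.* **Definition of $g_\sigma$.** Let $\kappa_\sigma>0$ and $\varphi_\sigma>0$ be the principal eigenvalue and eigenfunction of $-\Delta\varphi=\kappa V_\sigma\varphi$ in $H^1_0(\Omega)$. Using the first eigenfunction of $B_{\varepsilon/2}(z_\sigma)$ in the Rayleigh quotient gives $\kappa_\sigma\le1-1/K$.

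Let $\psi(s)=\int_0^s\theta$. This function is convex and satisfies $s-2\le\psi(s)\le(s-1)^+$. For $s\ge2$ it equals $s-s_0$, where $s_0$ is a constant. For parameters $0<\gamma\le1/K$ and $L\ge1$, define

$$g_\sigma(s)=\big(1-\theta(s/L)\big)(1+\gamma)\kappa_\sigma\psi(s)+\theta(s/L)\,s .$$

We have $(1+\gamma)\kappa_\sigma<1$. For $s>0$,

$$1-\frac{g_\sigma(s)}s=\big(1-\theta(s/L)\big)\Big(1-(1+\gamma)\kappa_\sigma\frac{\psi(s)}s\Big)$$

is a product of nonnegative nonincreasing functions. So $g_\sigma$ has the stated shape. Moreover $(1+\gamma)\kappa_\sigma\psi(s)\le g_\sigma(s)\le s^+$, which gives

$$\kappa_\sigma^{-1}g_\sigma(s)-s\ge\max(-2,\ \gamma s-4)\qquad(s\in\mathbb R).\tag{6.2}$$

In the rest of this proof, constants are independent of $\varepsilon$, $\gamma$ and $L$. We write $\Gamma=\Gamma(\varepsilon)$ and assume that $\gamma\Gamma$ exceeds a sufficiently large constant. We arrange this at the end.

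**A bound for all solutions.** Let $G$ denote both the Dirichlet Green function of $\Omega$ and the Green operator. For $y\in U_\sigma$, the standard estimates give

$$G(\cdot,y)\ge c\Gamma\ \text{ on }U_\sigma,\qquad G(\cdot,y)\le C\ \text{ on }U_{-\sigma},\qquad\operatorname{avg}_{B_{2\varepsilon}(z_\sigma)}G(\cdot,y)\le C\Gamma .\tag{6.3}$$

For a solution of (6.1) put

$$u_\sigma=\sigma u,\qquad P_\sigma=G\big(V_\sigma g_\sigma(u_\sigma)\big),\qquad H_\sigma=\Gamma\int V_\sigma g_\sigma(u_\sigma),\qquad H=\max(H_+,H_-).$$

Then $u_\sigma=P_\sigma-P_{-\sigma}+\sigma Gh$, and

$$P_\sigma\ge cH_\sigma,\qquad0\le P_{-\sigma}\le CH/\Gamma\qquad\text{on }U_\sigma.\tag{6.4}$$

Let $\langle\cdot\rangle_\sigma$ be the mean with respect to the measure $V_\sigma\varphi_\sigma\,dx$. Testing the equation for $P_\sigma$ with $\varphi_\sigma$ gives $\langle P_\sigma\rangle_\sigma=\kappa_\sigma^{-1}\langle g_\sigma(u_\sigma)\rangle_\sigma$. Therefore

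$$\big\langle\kappa_\sigma^{-1}g_\sigma(u_\sigma)-u_\sigma\big\rangle_\sigma=\langle P_{-\sigma}-\sigma Gh\rangle_\sigma .\tag{6.5}$$

Choose $\sigma$ with $H_\sigma=H$. By (6.2), (6.4) and (6.5), $c\gamma H\le4+CH/\Gamma+C\|h\|_\infty$. Since $\gamma\Gamma$ is large,

$$H\le C(1+\|h\|_\infty)/\gamma .\tag{6.6}$$

**Nonexistence.** Suppose $T\ge2$ and $\|h-T\|_\infty\le1$. Then $Gh\ge cT$ on $U_+$. Using (6.2) and (6.4)–(6.6) with $\sigma=+$, we find

$$-2\le\frac{CT}{\gamma\Gamma}-cT\le-\frac c2T .$$

This is false for a suitable fixed $T$.

**The case $h=0$.** Now $u_\sigma^+\le P_\sigma$ and $-\Delta u_\sigma^+\le K\varepsilon^{-2}u_\sigma^+$. By (T1), (6.3) and (6.6),

$$u_\sigma\le CH_\sigma\le C_1/\gamma\qquad\text{on }U_\sigma,\tag{6.7}$$

where $C_1\ge1$. Choose $L=C_1/\gamma$. Then $g_\sigma(u_\sigma)=(1+\gamma)\kappa_\sigma\psi(u_\sigma)$ on $U_\sigma$.

Let $I=\{\sigma:H_\sigma>0\}$. If $\sigma\notin I$, then $u_\sigma=-P_{-\sigma}\le0$.

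If $\sigma\in I$, then $u_\sigma>1$ somewhere in $U_\sigma$, so $H_\sigma\ge1/C$ by (6.7). Since $\gamma\Gamma$ is large, (6.4) and (6.6) give

$$u_\sigma\ge\tfrac c2H_\sigma\ge c_1\qquad\text{on }U_\sigma,$$

for a constant $c_1\in(0,1]$. For $s\ge c_1$ we have $(1+\gamma)\psi(s)-s\le\gamma s-c_1$. The right side of (6.5) is nonnegative, so (6.7) yields $0\le C\gamma H_\sigma-c_1$. Hence $u_\sigma\ge c_2/\gamma$ on $U_\sigma$ for a constant $c_2>0$.

Put $\gamma_0=\min(1/K,c_2/2)$ and take $\gamma\le\gamma_0$. Then $2\le u_\sigma\le L$ on $U_\sigma$ for each $\sigma\in I$, and $g_\sigma$ is affine on that range. So $u$ solves the linear problem

$$\mathcal L_Iu=-(1+\gamma)s_0\sum_{\sigma\in I}\sigma\kappa_\sigma V_\sigma,\qquad\mathcal L_I=-\Delta-(1+\gamma)\sum_{\sigma\in I}\kappa_\sigma V_\sigma .$$

Moreover, $\mathcal L_I$ is the linearization of (6.1) at $u$.

Finally, let $\varepsilon$ be so small that $\gamma\Gamma(\varepsilon)$ is large enough for every $\gamma\in[\gamma_0/2,\gamma_0]$. Weighted Dirichlet eigenvalues are discrete, so we can choose $\gamma$ in this interval such that all four operators $\mathcal L_I$ are invertible. Each $I\subset\{+,-\}$ then corresponds to at most one solution, and that solution is nondegenerate. A solution with $I=\{+,-\}$ changes sign. ∎

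## 7. Proof of Theorem 1

Fix $\varepsilon$ so that Propositions 3 and 6 both hold. This fixes $C_*$, $f_0$ and $T$. Given $q>1$, define $M$ by

$$M^{q-1}=4 .$$

We will require $M\ge M_0$ for a large constant $M_0$. This is the condition $q\le q_0$, and we take $M_0$ large enough that $q_0<2^*-1$.

For $j\ge1$ let $f_j=\Lambda_j^{t}$ with $t=M^j$. For $0<\delta\le(q-1)/2$, to be chosen last, define

$$\boxed{\,f(x,s)=\delta|s|^{q-1}s+\sum_{j=0}^\infty\Big|\frac s{M^j}\Big|^\delta f_j(x,s).\,}\tag{7.1}$$

Note that $M^\delta\le2$. In Steps 1 and 2, constants $C$ are independent of $M\ge M_0$, $\delta$, $j$ and $k$.

### Step 1: structure of $f$

Each $f_j$, $j\ge0$, is smooth and vanishes for $|s|\le M^j$. The quotient $f_j/s$ is nonnegative and, on each half-line, nondecreasing in $|s|$. Since the wells of one generation are disjoint,

$$|f_j/s|+|\partial_sf_j|\le C4^j,\qquad|f_j-\Lambda_j|\le C4^jM^j.\tag{7.2}$$

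The sum in (7.1) is locally finite and vanishes for $|s|\le1$. Hence $a=f/(|s|^{q-1}s)$ is smooth and $a\ge\delta$. If $M^k\le|s|<M^{k+1}$ with $k\ge0$, then

$$\sum_{j\le k}4^j|s/M^j|^\delta\le\sum_{j\le k}4^j2^{k+1-j}\le4^{k+1}\le4|s|^{q-1}.$$

With (7.2), this gives the upper bounds in (1.2).

Finally, $f/(|s|^\delta s)$ is positive and nondecreasing in $|s|$ on each half-line. This gives $f_s\ge(1+\delta)f/s$. Thus (1.2) holds, and (H1)–(H4) follow with $p=q+1$ and $\alpha=2+\delta$.

### Step 2: the a priori bound

Let $u\in H_0^1(\Omega)$ solve $-\Delta u=f(x,u)+h$, and suppose $A=\|u\|_\infty\ge M$. Choose $k\ge1$ with $M^k\le A<M^{k+1}$. Then $f_j(x,u)=0$ for $j>k$. So $u$ solves (2.2) with $t=M^k$ and

$$e=h+\delta|u|^{q-1}u+\sum_{j<k}(f_j-\Lambda_j)(x,u)+\sum_{j\le k}\big(|u/M^j|^\delta-1\big)f_j(x,u).$$

We estimate the last three terms.

- The first is at most $\delta A^q\le\delta4^{k+1}A$.
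- By (7.2), the second is at most $C4^kM^{k-1}\le C4^kA/M$.
- Wherever $f_j(x,u)\neq0$ we have $1\le|u|/M^j\le M^{k+1-j}$. So the third is at most $C4^k\omega A$, where
$$\omega=\omega(M,\delta)=\sum_{i\ge1}4^{-i}(M^{\delta i}-1).$$

For fixed $M$, dominated convergence gives $\omega\to0$ as $\delta\to0$. Proposition 3 now yields

$$A\le CC_*\big(M^{-1}+\delta+\omega\big)A+C_*4^{-k}\|h\|_\infty .$$

Choose $M_0$ so that $CC_*/M_0\le1/4$ and $M_0>8C_*(T+1)$. Given $M\ge M_0$, take $\delta$ so small that $CC_*(\delta+\omega)\le1/4$. Then $4^kA\le2C_*\|h\|_\infty$. Since $A^{q-1}\le4^{k+1}$, every solution satisfies

$$\|u\|_\infty<M\qquad\text{or}\qquad\|u\|_\infty^q\le8C_*\|h\|_\infty.\tag{7.3}$$

This proves part 2.

### Step 3: nonexistence

On $\overline\Omega\times[-M,M]$ we have $f=\delta|s|^{q-1}s+|s|^\delta f_0$. Since $f_0=0$ for $|s|\le1$,

$$f\to f_0\quad\text{and}\quad\partial_sf\to\partial_sf_0\qquad\text{uniformly on }\overline\Omega\times[-M,M]\text{ as }\delta\to0.\tag{7.4}$$

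Suppose $\|h-T\|_\infty\le1/2$. By (7.3) and the choice of $M_0$, any solution has $\|u\|_\infty<M$. For small $\delta$, (7.4) then shows that $u$ solves (6.1) with a forcing term within distance $1$ of $T$. Proposition 6 excludes this. Part 3 follows.

### Step 4: the exact count

By (7.3), all solutions of (1.1) satisfy $\|u\|_\infty<M$. By (7.4) and elliptic estimates, any sequence of solutions with $\delta_n\to0$ has a subsequence converging uniformly to a solution $u_0$ of (6.1) with $h=0$.

Two such sequences $u_n\ne u_n'$ cannot have the same limit $u_0$. Otherwise $(u_n-u_n')/\|u_n-u_n'\|_\infty$ would converge, along a subsequence, to a nonzero element of the kernel of $-\Delta-\partial_sf_0(x,u_0)$. This contradicts Proposition 6. The same argument, applied to normalized kernel elements, shows that $u_n$ is nondegenerate for large $n$.

Hence, for small $\delta$, problem (1.1) has at most four solutions and all are nondegenerate. It has at least three: zero, and the positive and negative solutions given by [2].

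Consider the Leray–Schauder degree of

$$u\mapsto u-G\big(f(\cdot,u)+\tau\big),\qquad0\le\tau\le T,$$

on a large ball of $C(\overline\Omega)$. By part 2 it is independent of $\tau$, and by Step 3 it is zero at $\tau=T$. At $\tau=0$ every solution has index $\pm1$. So the number of solutions is even, and it equals four.

Along any sequence $\delta_n\to0$, a subsequence of these four solutions converges to four distinct solutions of (6.1). By Proposition 6, one of the limits changes sign. Hence, for all small $\delta$, one solution of (1.1) changes sign. This proves part 1 and completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Let $f$ be given by (7.1). For $\beta$ in a small open ball $\mathcal U$ about $0$ in $C^1(\overline\Omega)$, put

$$f^\beta(x,s)=f(x,s)+\beta(x)|s|^{q-1}s .$$

If $\|\beta\|_\infty<\delta/2$, Step 1 of Section 7 shows that $f^\beta$ satisfies (1.2). Let $\mathcal S_\beta$ be the set of solutions of $-\Delta u-\lambda u=f^\beta(x,u)$ in $H_0^1(\Omega)$.

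**Compactness.** Apply (1.3) with $h=\lambda u+\beta|u|^{q-1}u$. For $u\in\mathcal S_\beta$ this gives

$$\|u\|_\infty^q\le C\big(1+|\lambda|\,\|u\|_\infty+\|\beta\|_\infty\|u\|_\infty^q\big).$$

If $\mathcal U$ is small enough, $\mathcal S_\beta$ is therefore bounded in $L^\infty$. By elliptic estimates it is compact in $C^1(\overline\Omega)$.

**Zero is isolated.** Suppose $0\ne u_n\in\mathcal S_\beta$ and $u_n\to0$. Along a subsequence, $u_n/\|u_n\|_\infty$ converges uniformly to some $\phi\in H_0^1(\Omega)\setminus\{0\}$ with $-\Delta\phi=\lambda\phi$. For $|s|\le1$ we have $f^\beta=(\delta+\beta)|s|^{q-1}s$. Test the equation for $u_n$ with $\phi$, divide by $\|u_n\|_\infty^q$ and pass to the limit. This gives $\int(\delta+\beta)|\phi|^{q+1}=0$, which is impossible.

**The other solutions are isolated for generic $\beta$.** Consider the $C^1$ map

$$\mathcal F:(H^1_0(\Omega)\setminus\{0\})\times\mathcal U\to H^{-1}(\Omega),\qquad\mathcal F(u,\beta)=-\Delta u-\lambda u-f^\beta(x,u).$$

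Its derivative in $u$ is Fredholm of index zero, so its full derivative has closed range.

At a zero of $\mathcal F$, suppose $\phi\in H_0^1(\Omega)$ annihilates that range. Then $\phi$ solves the linearized equation, and $\int\zeta|u|^{q-1}u\,\phi=0$ for all $\zeta\in C^1(\overline\Omega)$. So $\phi$ vanishes on the nonempty open set $\{u\ne0\}$, and (T3) gives $\phi=0$. Thus $0$ is a regular value of $\mathcal F$.

The projection $\mathcal F^{-1}(0)\to\mathcal U$ is then a $C^1$ Fredholm map of index zero between separable Banach manifolds. By the Sard–Smale theorem [16] it has a regular value $\beta$. For this $\beta$, all nontrivial solutions are nondegenerate and hence isolated.

The set $\mathcal S_\beta$ is compact and discrete, so it is finite. ∎
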